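\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand\bp{\mathbb P}
\newcommand\bk{\Bbbk}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cZ{\mathcal Z}
\newcommand\cD{\mathcal D}
\newcommand\fg{\mathfrak g}
\newcommand\hX{\widehat X}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\ev{ev}
\DeclareMathOperator\pa{par}

\title{Interpolation of Veronese varieties and sufficiently ample embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all Veronese varieties satisfy interpolation, in every
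dimension, degree and characteristic. In characteristic zero, we prove that
every smooth projective variety of dimension at least two satisfies
interpolation once it is embedded by a sufficiently high power of an ample
line bundle. We also show that interpolation implies strong interpolation in
every characteristic. In particular, smooth varieties of minimal degree
always satisfy strong interpolation.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{A little history}
Five general points of the plane lie on a conic, and $d+3$ general points of
$\bp^d$ lie on a rational normal curve. In 1922, Coble \cite{Cob} went up one
dimension and found a Veronese surface through nine general points of
$\bp^5$. These varieties all have minimal degree, and Landesman \cite{L}
proved that every smooth variety of minimal degree passes through as many
general points as a parameter count allows. They are also the first Veronese
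varieties. We show that the same conclusion holds for all Veronese varieties,
and for high Veronese re-embeddings of any smooth variety.

\subsection{Description of interpolation}
We work over an algebraically closed field $\bk$. Let $U$ be an integral
closed subscheme of the Hilbert scheme of $\bp^r$ whose general member is
integral of dimension $n<r$. Meeting a plane of codimension $n+\lambda$, with
$0\le\lambda\le r-n$, should impose $\lambda$ conditions on $U$. Write
$\dim U=s(r-n)+\rho$ with $0\le\rho<r-n$. Following \cite[\S3.1]{L}, we say
that $U$ satisfies
\begin{enumerate}
\item \textbf{interpolation} if, given any $s$ points and any plane of
codimension $n+\rho$, some member of $U$ meets them all;
\item \textbf{strong interpolation} if, given any planes of codimensions
$n+\lambda_i$ with $\sum\lambda_i\le\dim U$, some member of $U$ meets them all.
\end{enumerate}
A variety lying on a unique component of the Hilbert scheme has one of these
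properties if that component does.

\subsection{Main results}
Our first theorem answers a question of Landesman and Patel \cite{LP}, which
is also \cite[Question 9.1.1]{L}.

\begin{theorem}\label{thm:veronese}
Let $n\ge1$, $d\ge2$ and $N=\binom{n+d}{d}$. In every characteristic, the
$d$-Veronese embedding of $\bp^n$ satisfies strong interpolation. In
particular, $N+n+1$ general points of $\bp^{N-1}$ lie on a $d$-Veronese
variety of dimension $n$.
\end{theorem}

The second answers the last question of \cite[\S9.6]{L} for smooth varieties
in characteristic zero.

\begin{theorem}\label{thm:ample}
Suppose $\operatorname{char}\bk=0$. Let $X$ be a smooth connected projective
variety of dimension $n\ge2$, let $B$ be an ample line bundle, and let $L_0$
be any line bundle. For all $k\gg0$, the embedding $X\subset\bp^{N-1}$ by the
complete linear system of $L_0\otimes B^k$ has the following properties.
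\begin{enumerate}
\item For every $t$, evaluation of the global sections of the normal bundle
at $t$ general points has maximal rank.
\item Every integral closed $\mathrm{PGL}_N$-stable subscheme of the Hilbert
scheme containing $[X]$ satisfies strong interpolation.
\end{enumerate}
\end{theorem}

Part (2) applies to each component of the Hilbert scheme through $[X]$,
whether or not $X$ is obstructed. It also applies to the orbit closure of
$[X]$. Thus $N+n+1$ general points lie on a translate of $X$ exactly when the
stabilizer of $X$ has dimension at most $n(n+2)$.

\begin{theorem}\label{thm:strong}
Interpolation and strong interpolation are equivalent in every
characteristic. Hence smooth varieties of minimal degree satisfy strong
interpolation in every characteristic.
\end{theorem}

\subsection{Earlier work}
Theorem \ref{thm:veronese} was known for $n=1$ and for $(n,d)=(2,2)$
\cite{Cob,L}. In characteristic zero, Landesman and Patel \cite{LP} proved it
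for $(n,d)=(2,3)$, where Deopurkar and Patel \cite{DP} later counted the
solutions, and Shang \cite{Sh} proved it for $d=2$ and $n$ odd. For curves,
interpolation was settled in the nonspecial range by Atanasov, Larson and
Yang \cite{ALY} and in the Brill--Noether range by Larson and Vogt \cite{LV}.
The earlier results that we know in higher dimension concern particular
families, such as scrolls \cite{EP,Cos,L} and del Pezzo surfaces \cite{LP}.
The equivalence in Theorem \ref{thm:strong} is proved in \cite[\S3.1]{L} for
local complete intersections in characteristic zero whose normal bundle has
no $H^1$.

Several of our tools are borrowed. Association, or the Gale transform, was
applied to interpolation in \cite{Cob,EP,LP}. Bounding the dimension of an
image by leading monomials is the tropical method used by Draisma \cite{Dr}
for secant varieties. Section \ref{sec:kernel} is in the spirit of the
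stationarity arguments for secant defects in \cite{Ad,BC}. Section
\ref{sec:pairs} uses flag valuations as in \cite{LM} and a variant of the
differential Horace method of Alexander and Hirschowitz \cite{AH}.

\subsection{Overview and notation}
We prove Theorem \ref{thm:strong} in Section \ref{sec:general} and Theorem
\ref{thm:veronese} in Section \ref{sec:veronese}. Section \ref{sec:setup}
reduces Theorem \ref{thm:ample} to three propositions, which are proved in
Sections \ref{sec:base}--\ref{sec:pairs}. Section \ref{sec:questions} lists
some questions that remain.

Throughout, $m=n+1$, the standard basis of $\mathbb Z^m$ is $e_0,\dots,e_n$,
and $|x|$ is the sum of the coordinates of $x$. We put
$\Delta_d=\{\alpha\in\mathbb Z_{\ge0}^m:|\alpha|=d\}$. A section is
\textbf{singular} at a point if its value and differential vanish there.

\section{Interpolation in general}\label{sec:general}

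Let $U$ be as above, and let $Y_t\subset(\bp^r)^t$ be the image of the
$t$-fold fiber power of the universal family over $U$. This fiber power is
proper and flat over $U$ with irreducible generic fiber, so $Y_t$ is closed
and irreducible.

\begin{proposition}\label{prop:criterion}
Interpolation and strong interpolation are both equivalent to
\begin{equation}\label{eq:criterion}
\dim Y_t=\min\{tr,\ tn+\dim U\}\qquad\text{for all }t.
\end{equation}
\end{proposition}

\begin{proof}
Assume interpolation. Then $Y_t=(\bp^r)^t$ for $t\le s$. Each fiber of
$Y_{s+1}\to Y_s$ meets every plane of codimension $n+\rho$, so
$\dim Y_{s+1}\ge sr+n+\rho=(s+1)n+\dim U$. The fiber power is therefore
generically finite over $Y_t$ for $t=s+1$, and hence for all larger $t$. This
gives \eqref{eq:criterion}.

Next assume \eqref{eq:criterion}. We use \cite[Theorem A]{CCLMZ}, valid in
every characteristic: if $Y\subset(\bp^r)^t$ is closed and irreducible and
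$\sum a_i=\dim Y$, then $Y$ meets a general product of planes of codimensions
$a_i$ if and only if $\sum_{i\in J}a_i\le\dim\mathrm{pr}_J(Y)$ for all
$J\subset\{1,\dots,t\}$. After adding planes, we may suppose
$\sum_{i=1}^t\lambda_i=\dim U$. Since $\mathrm{pr}_J(Y_t)=Y_{\#J}$, the
numbers $a_i=n+\lambda_i$ satisfy these conditions for $Y=Y_t$. So $Y_t$
meets a general product of such planes, and by properness it meets every one.
This is strong interpolation, which clearly implies interpolation.
\end{proof}

Theorem \ref{thm:strong} follows, since smooth varieties of minimal degree
satisfy interpolation in every characteristic by \cite[Theorem 1.3.1]{L}.

\section{Interpolation of Veronese varieties}\label{sec:veronese}

Here $\bk$ has any characteristic. Let $v(x)=(x^\gamma)_{\gamma\in\Delta_d}$
be the Veronese map. For each $\alpha\in\Delta_d$, take a vector $p_\alpha$
of $m$ indeterminates, and form the $N\times N$ matrix
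$\mathsf P=(p_\alpha^\gamma)_{\alpha,\gamma}$ with rows $v(p_\alpha)$.

\begin{proposition}\label{prop:independent}
The matrix $\mathsf P$ is invertible, and the $mN$ rational functions
$c_{j\gamma}=(\mathsf P^{-1})_{de_j,\gamma}$, for $0\le j\le n$ and
$\gamma\in\Delta_d$, are algebraically independent over $\bk$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:veronese}, assuming Proposition
\ref{prop:independent}]
We have $v(e_j)=\sum_\gamma c_{j\gamma}v(p_\gamma)$. So a general $m\times N$
matrix is the matrix of the vectors $v(e_j)$ in some basis $v(p_\gamma)$.
Hence a general $(N+m)$-tuple in $\bk^N$ is $\mathrm{GL}_N$-equivalent to a
tuple in the image of $v$. The Hilbert scheme is smooth of dimension
$N^2-m^2=(N+m)(N-m)$ at a Veronese variety \cite[Proposition 5.3.2]{L}, and
the codimension of the variety is $N-m$. Thus interpolation holds, and
Proposition \ref{prop:criterion} gives strong interpolation.
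\end{proof}

\subsubsection*{Idea of proof of Proposition \ref{prop:independent}}
We cannot use tangent spaces, since the normal bundle of the Veronese surface
fails interpolation in characteristic $2$ \cite[\S7.2]{L}. Instead we expand
$c_{j\gamma}$ as a sum over paths in $\Delta_d$, weighted so that one path
dominates. Independence of the dominant monomials then comes down to a
discrete maximum principle.

\medskip
Order the indices $0,\dots,n$ cyclically. For $\gamma\ne de_j$, let $i$ be
the first index after $j$ with $\gamma_i>0$, and put
$\pa_j(\gamma)=\gamma-e_i+e_j$.

\begin{lemma}\label{lem:paths}
The matrix $\mathsf P$ is invertible. For suitable real weights on the
indeterminates, each $c_{j\gamma}$ expands as a series of Laurent monomials
whose weights tend to infinity, with a unique term $\mu_{j\gamma}$ of least
weight. These terms satisfy
\[
\mu_{j,de_j}=1/p_{de_j}^{de_j},\qquad
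\mu_{j\gamma}=-\mu_{j\alpha}\,p_\alpha^\gamma/p_\gamma^\gamma
\quad\text{for }\alpha=\pa_j(\gamma).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the skew form with $\omega(e_i,e_l)=1$ for $i<l$, and let
$\epsilon>0$ be small. Choose weights so that $p_\alpha^\gamma$ has weight
$\frac12\|\alpha\|^2-\langle\alpha,\gamma\rangle+\epsilon\omega(\alpha,\gamma)$,
using the Euclidean norm. This is possible because an affine function of
$\gamma\in\Delta_d$ is the restriction of a linear one. The matrix
$\mathsf Q_{\alpha\gamma}=p_\alpha^\gamma/p_\gamma^\gamma$ has diagonal
entries $1$, and its other entries have weight
\[
\tfrac12\|\gamma-\alpha\|^2+\epsilon\omega(\alpha,\gamma-\alpha)\ge\tfrac12 .
\]
So $\mathsf Q$ is invertible, with inverse $\sum_{s\ge0}(1-\mathsf Q)^s$. It
follows that $p_{de_j}^{de_j}c_{j\gamma}$ is the sum, over all paths from
$de_j$ to $\gamma$ in the complete graph on $\Delta_d$, of the product of the
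$-\mathsf Q_{\alpha\alpha'}$ along the path.

A step satisfies $\frac12\|\alpha'-\alpha\|^2\ge\alpha_j-\alpha'_j$, with
equality exactly when $\alpha'-\alpha=e_i-e_j$ for some $i$. Thus for
$\epsilon=0$ the lightest paths take the step $e_i-e_j$ exactly $\gamma_i$
times for each $i\neq j$, in any order. For small $\epsilon$ the lightest
path is among these. If its steps are $s_1,s_2,\dots$, the coefficient of
$\epsilon$ in its weight is $\omega(de_j,\gamma)+\sum_{a<b}\omega(s_a,s_b)$.
For distinct $i,l,j$, we have $\omega(e_i-e_j,e_l-e_j)=1$ when $j,i,l$ are in
cyclic order, and $-1$ otherwise. So there is a unique lightest path, which
uses the indices $i$ in the order $j-1,j-2,\dots,j+1$ modulo $m$. Deleting
its last step gives the lightest path to $\pa_j(\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:independent}]
It suffices to show that the exponent vectors of the $\mu_{j\gamma}$ are
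linearly independent over $\mathbb R$. Distinct monomials in the
$c_{j\gamma}$ then have distinct leading monomials, with coefficients $\pm1$,
and so are linearly independent over $\bk$.

The exponent vectors are the rows of a square matrix. An element of its
kernel is a collection of linear forms $u_\alpha$ on $\mathbb R^m$ such that
every $\mu_{j\gamma}$ has weight zero when $p_\alpha^\gamma$ is given weight
$u_\alpha(\gamma)$. Put $h(\gamma)=u_\gamma(\gamma)$. By Lemma
\ref{lem:paths}, $h(de_j)=0$, and $u_\alpha(\gamma)=h(\gamma)$ whenever
$\alpha=\pa_j(\gamma)$.

Fix $\alpha$. For $j$ in the support of $\alpha$, let $j^+$ be the next
element of the support in cyclic order, going once around if $\alpha=de_j$.
If $i\ne j$ lies in the cyclic interval $(j,j^+]$, then
$\pa_j(\alpha+e_i-e_j)=\alpha$. Hence
\begin{equation}\label{eq:step}
u_\alpha(e_i-e_j)=h(\alpha+e_i-e_j)-h(\alpha).
\end{equation}
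Suppose $\alpha$ is not a vertex of $\Delta_d$. The nonzero vectors
$e_{j^+}-e_j$ sum to zero. So $\alpha$ is the average of the points
$\alpha+e_{j^+}-e_j$, and by \eqref{eq:step}, $h(\alpha)$ is the average of
the values of $h$ there. Therefore an extreme point of the convex hull of the
maximizers of $h$ must be a vertex of $\Delta_d$. The same holds for $-h$, so
$h=0$. Finally, $\alpha$ and the vectors $e_i-e_j$ in \eqref{eq:step} span
$\mathbb R^m$, so every $u_\alpha$ is zero.
\end{proof}

\section{The set-up for sufficiently ample embeddings}\label{sec:setup}

From now on, $\operatorname{char}\bk=0$ and $n\ge2$.

\subsection{Conventions}
Treating the residue classes of $k$ separately, we may assume $B$ is very
ample. Shifting $k$, we may assume $L_0^{-1}$ has a nonzero section. Put
\[
R_j=H^0(X,L_0\otimes B^j),\quad H=R_k,\quad N=\dim H,\quad
\delta=B^n,\quad C=5+n!\,\delta^{n-2}.
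\]
Fix a finite map $\pi:X\to\bp^n$ with $\pi^*\mathcal O(1)=B$. Next fix an
integer $c$, large in terms of these data, and finally let $k$ be large. The
word \textbf{bounded} and the symbol $O(\cdot)$ refer to bounds that may
depend on $c$ but not on $k$.

Let $\hX\subset H^*\smallsetminus\{0\}$ be the cone over $X$, and let
$T_p\subset H^*$ be its tangent space at $p$, of dimension $m$. A section
$\nu$ of the normal bundle $\cN$ has values $\nu(p)\in H^*/T_p$. There is an
exact sequence $0\to\mathcal E\to H^*\otimes\mathcal O_X(1)\to\cN\to0$, where
$\mathcal E$ is an extension of $T_X$ by $\mathcal O_X$. So the map
$\End(H^*)\to H^0(\cN)$ has kernel and cokernel of bounded dimension. Call
its kernel $\fg$.

\begin{theorem}\label{thm:rank}
Let $k\gg0$, and let $V\subset H^0(\cN)$ be any subspace containing the image
of $\End(H^*)$. For every $t$ and general $p_1,\dots,p_t$, the evaluation map
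$\ev_t:V\to\bigoplus_i H^*/T_{p_i}$ has maximal rank.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:ample}, assuming Theorem
\ref{thm:rank}]
For (1), take $V=H^0(\cN)$. For (2), let $U$ be the given subscheme, and let
$V\subset H^0(\cN)$ be a limit of tangent spaces at smooth points of $U$
tending to $[X]$. It contains the image of $\End(H^*)$ because $U$ is
$\mathrm{PGL}_N$-stable. By semicontinuity, evaluation at $t$ general points
has maximal rank on the tangent space at a general point of $U$. So the map
from the $t$-fold fiber power to $(\bp^{N-1})^t$ has a differential of maximal
rank, and \eqref{eq:criterion} holds.
\end{proof}

\subsection{Association}
Write $V=(\End(H^*)/\fg)\oplus V_0$, so that $\dim V_0$ is bounded. Let
$w\in\{m-1,m,m+1\}$ and $W=\bk^w$. A \textbf{pair} is an element
$(p,q)\in\hX\times W$. We regard $F=(F_0,\dots,F_{w-1})\in H^w$ as a
functional on $H^*\otimes W$. It kills $T_p\otimes q$ exactly when
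$q\cdot F=\sum q_jF_j$ is singular at $p$. These are the $m$ linear
\textbf{conditions} of the pair. A pair is \textbf{good} for a subspace
$\cL\subset H^w$ if its conditions are independent on $\cL$.

For a \textbf{configuration} $Z=(p_i,q_i)_{i\in I}$ of pairs, define
\begin{gather*}
\sigma(Z)=\sum p_i\otimes q_i,\qquad
\cD_Z=\{(\nu,v)\in V_0\times(H^*)^I: v_i\equiv\nu(p_i)\bmod T_{p_i}\},\\
\psi_Z:\cD_Z\to H^*\otimes W,\quad(\nu,v)\mapsto\sum v_i\otimes q_i,
\qquad \cL_Z=(\operatorname{im}\psi_Z)^\perp\subset H^w .
\end{gather*}
The spaces $\cD_Z$ form a vector bundle $\cD$ on $(\hX\times W)^I$. Call $Z$
\textbf{admissible} if the $p_i$ are distinct in $X$, the $w$ coordinates of
$(q_i)_i$ form a basis for the linear relations among the $p_i$, and
$d\sigma$ is surjective at $Z$. Admissible configurations form a smooth open
subset of $\sigma^{-1}(0)$.

\begin{lemma}\label{lem:gale}
Let $Z$ be admissible with $N+w$ pairs, and let $\ev$ be evaluation at its
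points. Then $\ev$ is injective if $\dim\ker\psi_Z\le\dim\fg$, and surjective
if $\psi_Z$ is surjective.
\end{lemma}

\begin{proof}
The $p_i$ span $H^*$. So $\sum v_i\otimes q_i=0$ if and only if $v_i=Ap_i$
for some $A\in\End(H^*)$, which is then unique. The map
$(\nu,A)\mapsto\nu-A$ sends $\ker\psi_Z$ onto $\ker\ev$ with kernel $\fg$.
Counting dimensions now shows that $\psi_Z$ and $\ev$ have cokernels of the
same dimension.
\end{proof}

\subsection{Adding pairs}
Let $\cZ_0$ be a component of $\sigma^{-1}(0)$ whose general member is
admissible, with $N-\tau$ pairs. For $t\le\tau+w$, a general member of
$\cZ_0\times(\hX\times0)^t$ is admissible. Let $\cZ_t$ be the unique
component of $\sigma^{-1}(0)$ containing it.

Take an admissible $Z\in\cZ_t$ and general pairs $(p'_j,q'_j)$, for
$1\le j\le s$, where $t+s\le\tau+w$. Since $\sigma$ is smooth at $Z$, there
is a formal arc $Z(\epsilon)$ through $Z$ with
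$\sigma(Z(\epsilon))=-\epsilon\sum p'_j\otimes q'_j$. Appending the pairs
$(p'_j,\epsilon q'_j)$ gives an arc in $\cZ_{t+s}$. Choose lifts
$\tilde\nu(p'_j)\in H^*$ of $\nu(p'_j)$, linear in $\nu\in V_0$. After
rescaling the $T_{p'_j}$ by $\epsilon$, the map $\psi$ at the generic point
of this arc becomes
\begin{equation}\label{eq:Psi}
\begin{aligned}
\Psi_\epsilon:\cD_{Z(\epsilon)}\oplus\bigoplus_jT_{p'_j}&\to H^*\otimes W,\\
(\nu,v,v')&\mapsto\psi_{Z(\epsilon)}(\nu,v)
+\sum_j(\epsilon\tilde\nu(p'_j)+v'_j)\otimes q'_j .
\end{aligned}
\end{equation}
If the new pairs cut $\cL_Z$ down to zero, then $\Psi_0$ is surjective. If
their conditions are independent on $\cL_Z$, then $\ker\Psi_0=\ker\psi_Z$.

\subsubsection*{Idea of proof of Theorem \ref{thm:rank}}
The difficulty is that the $q_i$ are determined by the $p_i$. In
\eqref{eq:Psi}, however, the $q'_j$ are free. So we build an explicit
configuration containing most of the points, remove its bounded excess kernel
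by deforming it, and finish with free pairs. These steps are the next three
propositions.

\begin{proposition}\label{prop:base}
There is a component $\cZ_0$ as above whose general member has all
$q_i\ne0$, with
$\tau=\frac{\delta}{(n-1)!}(c+c_0)k^{n-1}+O(k^{n-2})$ for some $c_0$
independent of $c$, such that the following hold. For $w=m-1$ and general
$Z\in\cZ_0$,
\begin{enumerate}
\item[(a)] $\dim\cL_Z\le n\tau+\frac{\delta}{(n-1)!}k^{n-1}+O(k^{n-2})$.
\end{enumerate}
For $w\ge m$, bounded $t$ and general $Z\in\cZ_t$,
\begin{enumerate}
\item[(b)] $\dim\ker\psi_Z$ is bounded, and $\cL_Z+(y^CR_{k-C})^w$ has
bounded codimension in $H^w$ for general $y\in H^0(B)$;
\item[(c)] all pairs outside a closed set of codimension at least $2$ are
good for $\cL_Z$;
\item[(d)] for all but boundedly many $i$, some pair $(p_i,q)$ is good for
$\cL_Z$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:kernel}
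For $w\ge m$, there is a bounded $t$ such that $\dim\ker\psi_Z\le\dim\fg$ for
general $Z\in\cZ_t$.
\end{proposition}

\begin{proposition}\label{prop:pairs}
Let $\cL\subset H^w$ be a subspace of codimension at least $m$.
\begin{enumerate}
\item[(a)] If $s\ge\frac1m\dim\cL+w(\delta k+1)^{n-1}$, then $s$ general
pairs cut $\cL$ down to zero.
\item[(b)] If $\cL+(y^CR_{k-C})^w$ has bounded codimension in $H^w$ for
general $y\in H^0(B)$, then any number $s$ of general pairs impose
$\min\{ms,\dim\cL\}$ independent conditions on $\cL$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rank}, assuming Propositions
\ref{prop:base}--\ref{prop:pairs}]
First let $w=m-1$ and take a general $Z\in\cZ_0$. Since $n<m$ and $c$ is
large, Propositions \ref{prop:base}(a) and \ref{prop:pairs}(a) show that
$\tau+w$ general pairs cut $\cL_Z$ down to zero. So $\Psi_0$ is surjective.
By semicontinuity and Lemma \ref{lem:gale}, $\ev_{N+m-1}$ is surjective.

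Next let $w\in\{m,m+1\}$. Take $t$ and $Z$ as in Proposition
\ref{prop:kernel}, and add $\tau+w-t$ general pairs. By Propositions
\ref{prop:base}(b) and \ref{prop:pairs}(b), either $\Psi_0$ is surjective or
$\dim\ker\Psi_0\le\dim\fg$. So $\ev_{N+w}$ has maximal rank. Since
$\dim V=N^2+O(1)<(N+m+1)(N-m)$, the map $\ev_{N+m+1}$ is injective. Thus
evaluation is surjective at fewer than $N+m$ points, injective at more, and
of maximal rank at exactly $N+m$.
\end{proof}

\section{Base case: a configuration of simplices}\label{sec:base}

In this section we prove Proposition \ref{prop:base}. Put $d=k-c$ and
$\mathbb A=\{x\in\bk^m:|x|=d\}$. Let $P_j$ be the space of polynomials of
degree at most $j$ on $\mathbb A$, which we also view as forms of degree $j$.
Write $\binom x\alpha=\prod_i\binom{x_i}{\alpha_i}$. The polynomials
$\binom x\alpha$ with $\alpha\in\Delta_d$ restrict to the delta functions on
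$\Delta_d$, so $P_d\to\bk^{\Delta_d}$ is an isomorphism. Likewise,
$P_c\to\bk^{z-\Delta_c}$ is an isomorphism when $|z|=k$.

\subsection{Two lemmas on simplices}
Given $z^{(0)},\dots,z^{(w-1)}\in\bk^m$ with $|z^{(j)}|=k$, let $\Gamma$ be
the disjoint union of $\Delta_d$ and the sets $z^{(j)}-\Delta_c$. Define a
function $\lambda_j$ on $\Gamma$ by
\[
\lambda_j(\alpha)=\binom{z^{(j)}}{\alpha}\quad(\alpha\in\Delta_d),\qquad
\lambda_j(z^{(j)}-\beta)=-\binom{z^{(j)}}{\beta}\quad(\beta\in\Delta_c),
\]
and by zero elsewhere. A function $r$ on $\Gamma$ \textbf{kills} $f$ if
$\sum_{x\in\Gamma} r(x)f(x)=0$.

\begin{lemma}\label{lem:relations}
Each $\lambda_j$ kills $P_k$. If the $z^{(j)}$ are general and $0\le a\le c$,
every function killing $P_{k-a}$ is uniquely of the form
$\sum_j\lambda_jg_j$ with $g_j\in P_a$.
\end{lemma}

\begin{proof}
The $\binom x\gamma$ with $|\gamma|\le k$ span $P_k$. For $|z|=k$,
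Vandermonde's identity gives
\[
\sum_{\alpha\in\Delta_d}\binom z\alpha\binom\alpha\gamma
=\binom z\gamma\binom{k-|\gamma|}{c}
=\sum_{\beta\in\Delta_c}\binom z\beta\binom{z-\beta}{\gamma}.
\]
This proves the first claim. Restricting to $z^{(j)}-\Delta_c$ proves
uniqueness, so the sums $\sum\lambda_jg_j$ form a space of dimension
$w\cdot\#\Delta_a$.

It remains to show that $\Gamma$ imposes at least $\#\Gamma-w\cdot\#\Delta_a$
conditions on $P_{k-a}$. We may specialize so that all $z^{(j)}_0$ equal the
same non-integer $z_0$, keeping the simplices disjoint. Let
$\mathcal I\subset P_{d+1}$ be the subspace vanishing on $\Delta_d$. Its
restriction to a hyperplane missing $\Delta_d$ is injective, so by a
dimension count it gives all polynomials of degree at most $d+1$ there. It
therefore separates any bounded set of points on that hyperplane. Apply this
to the hyperplanes $x_0=z_0-i$, for $0\le i<c-a$, using the subspaces
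$\mathcal I\cdot\prod_{l<i}(x_0-z_0+l)\subset P_{k-a}$. We find that
$\Delta_d$ and the points $z^{(j)}-\beta$ with $\beta_0<c-a$ impose
independent conditions. Exactly $w\cdot\#\Delta_a$ points remain.
\end{proof}

\begin{lemma}\label{lem:layers}
Fix $n\ge1$ and $a,b\ge0$, and let $d\gg0$. If $f\in P_{d+b}$ vanishes on
$\Delta_d$ and is singular at the points with $a\le\alpha_1<a+b$, then $f=0$.
\end{lemma}

\begin{proof}
The polynomial $f$ vanishes on each hyperplane $x_1=i$ with $a\le i<a+b$.
This is clear for $n=1$. For $n>1$ it follows by induction, as the
restriction is singular along a whole copy of $\Delta_{d-i}$. The quotient of
$f$ by these $b$ linear factors lies in $P_d$ and still vanishes on
$\Delta_d$.
\end{proof}

\subsection{The construction}
The direct sum $R=\bigoplus_{j\ge0}R_j$ is a finitely generated module over
the coordinate ring $P$ of $\bp^n$. Choose generators $s_i$ of degrees $a_i$.
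As $c$ is large, we may assume that $a_i\le c-n$ and that their syzygies are
generated in degrees at most $c$. Let $M$ be the finite-dimensional space of
degree-preserving $P$-linear maps $R\to P$. Each has the form
$F\mapsto\Tr(uF)$ for a rational section $u$ of $L_0^{-1}$, regular over the
complement of the branch divisor of $\pi$, and we identify the map with $u$.
We have $M\ne0$ because $H^0(L_0^{-1})\neq0$.

Fix a general point $\zeta$ in an affine chart of $\bp^n$. Given $z\in\bk^m$
with $|z|=k+1$, identify $\mathbb A$ with this chart by
$x\mapsto\zeta+(x_1-z_1,\dots,x_n-z_n)$. The position of $z-\Delta_{c+1}$ in
$\bp^n$ is then independent of $z$, and avoids the branch divisor. If
$u\in M$ vanishes on the preimage of $z-(1,\dots,1)-\Delta_{c-n}$, then all
$\Tr(us_i)$ vanish, so $u=0$. Hence this preimage contains a set $\Theta$ of
$\dim M-1$ points on which exactly one line $\bk u\subset M$ vanishes. Now
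choose $z$ general, with no integer coordinate, so that $\pi$ is \'etale and
$u$ is nowhere zero on
\[
\Omega=\pi^{-1}(\Delta_d).
\]

Start with $z^{(j)}=z-e_j$, where $e_m=e_0$, and note that
$\Theta\subset\pi^{-1}(z^{(j)}-\Delta_c)$ for every $j$. Let the $z^{(j)}$
move independently, subject to $|z^{(j)}|=k$. Over a connected \'etale
neighborhood of the starting point, the points of
$\pi^{-1}(z^{(j)}-\Delta_c)$ are given by sections. So $\Theta$ moves to a
subset $\Theta_j$ of this set, and $u$ moves to a generator $u_j$ of the line
in $M$ vanishing on $\Theta_j$. Lift all the points to $\hX$, and pull the
$\lambda_j$ back by $\pi$. Form the configuration consisting of
\begin{itemize}
\item each $p\in\Omega$, with $q=(\lambda_j(p)u_j(p))_j$;
\item for each $j$, each $p\in\pi^{-1}(z^{(j)}-\Delta_c)$ at which $u_j$ does
not vanish throughout the family, with $q$ equal to $\lambda_j(p)u_j(p)$ in
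coordinate $j$ and zero in the others.
\end{itemize}
Since $\lambda_j$ kills $\Tr(u_jF)$ for $F\in H$, this irreducible family
lies in $\sigma^{-1}(0)$. Its general member has distinct points and nonzero
$q$'s. It has $\delta\binom{d+n}{n}+O(1)$ pairs, which gives the formula for
$\tau$ on comparing with the Hilbert polynomial $N$.

\begin{lemma}
A general member of this family is admissible.
\end{lemma}

\begin{proof}
Let $r$ be a linear relation among the points of $\pi^{-1}(\Gamma)$. The
function $x\mapsto\sum_{\pi(p)=x}r(p)s_i(p)$ kills $P_{k-a_i}$. By Lemma
\ref{lem:relations}, it equals $\sum_j\lambda_jg_{ij}$ with
$g_{ij}\in P_{a_i}$. By uniqueness in that lemma, for each $j$ the $g_{ij}$
satisfy the syzygies of the $s_i$, so they define some $u'_j\in M$. As the
$s_i$ span the functions on each fiber, $r=\sum\lambda_ju'_j$. If $r$ is
supported on our configuration, it vanishes on every $\Theta_j$, so
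$u'_j\in\bk u_j$. Thus the $\lambda_ju_j$ form a basis of the relations.

If $d\sigma$ is not surjective, then some nonzero $F\in H^w$ satisfies
\begin{equation}\label{eq:smooth}
F_j=0\ \text{ for all }j,\qquad\sum_j\lambda_ju_j\,dF_j=0
\qquad\text{on }\Omega .
\end{equation}
Consider the set of all tuples $(z^{(j)})$ for which \eqref{eq:smooth} has a
nonzero solution for some choice of nonzero $u_j\in M$. It is closed, because
$\bp(M)^w$ is proper. So it suffices to find one tuple outside it.

Take $z_1^{(j)}=2c(j+1)$, with the other coordinates non-integers. On
$\Delta_d$, the support of $\lambda_j$ is then $\{\alpha_1\le2c(j+1)\}$.
Given a nonzero solution, let $j$ be maximal with $F_j\ne0$. For
$g\in H^0(B^c)$, the polynomial $\Tr(u_jgF_j)\in P_{d+2c}$ vanishes on
$\Delta_d$ and is singular where $2cj<\alpha_1\le2c(j+1)$. It is zero by
Lemma \ref{lem:layers}. Since $H^0(B^c)$ spans the generic fiber of
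$\pi_*B^c$ and the trace form is nondegenerate, $u_jF_j=0$. This is a
contradiction.
\end{proof}

We let $\cZ_0$ be the component containing this family.

\subsection{Specializing the simplices}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Put $\ell_j=1-x_j/z_j$ for $0\le j\le n$, and $\ell_m=\ell_0$. Since
$|z|\ne d$, the functions $\ell_0,\dots,\ell_n$ are a basis of $P_1$. We use
them as homogeneous coordinates on $\bp^n$, and write
$\partial_j=\partial/\partial\ell_j$. We have
$\binom{z-e_j}{\alpha}=\binom z\alpha\ell_j(\alpha)$. So in the starting
member of the family, the vector $q$ attached to $p\in\Omega$ is a nonzero
multiple of $(\ell_0(p),\dots,\ell_{w-1}(p))$. The pairs on $\Omega$ thus cut
out
\[
\cL_\Omega=\Big\{F\in H^w:\ \sum\ell_jF_j=0\text{ and }
\sum\ell_j\,dF_j=0\text{ on }\Omega\Big\}.
\]
Specialize a general $Z\in\cZ_t$ to the starting member with $t$ pairs
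$(p,0)$ appended. Then $\cL_Z$ tends to a subspace $\cL'\subset\cL_\Omega$ of
the same dimension. By semicontinuity, it suffices to prove the assertions
about $\cL_Z$ for $\cL'$. For (c), this uses the properness of
$X\times\bp W$.

\smallskip
(a) Here $w=n$. For $F\in\cL_\Omega$, the section
$G=\sum\ell_jF_j\in R_{k+1}$ vanishes on $\Omega$. Suppose $G=0$. Then $F_0$
is determined by the other $F_j$, and $\sum F_j\ell_j=\sum F_j\,d\ell_j=0$ on
$\Omega$. As $\pi$ is \'etale there, all $F_j$ vanish on $\Omega$. Since $R_c$
separates the points of each fiber, $\Omega$ imposes independent conditions
on $R_k$ and $R_{k+1}$. Hence
\[
\dim\cL_\Omega\le(\dim R_{k+1}-\#\Omega)+(n-1)(N-\#\Omega),
\]
which gives (a).

\smallskip
(b) Now $w\ge m$. For a form $f$ of degree $a$ and
$h=(h_0,\dots,h_n)\in R_{k-a}^m$, define $F^{f,h}\in H^w$ by
\[
F^{f,h}_j=(a-1)fh_j-(\ell\cdot h)\,\partial_jf\qquad(0\le j\le n),
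\]
with $F_m^{f,h}=0$ if $w=m+1$. Dot products with $h$ run over the indices
$0,\dots,n$. In local trivializations, Euler's formula gives
\begin{equation}\label{eq:euler}
\sum\ell_jF_j^{f,h}=-f\,(\ell\cdot h),\qquad
\sum\ell_j\,dF_j^{f,h}=-f\,(\ell\cdot dh+a\,h\cdot d\ell).
\end{equation}
Take $f=\binom x\alpha$ with $\alpha\in\Delta_d$, and $h\in(y^CR_{c-C})^m$.
As $c$ is large, $h$ can have arbitrary $1$-jets on $\pi^{-1}(\alpha)$. By
\eqref{eq:euler}, the $m\cdot\#\Omega$ conditions defining $\cL_\Omega$ are
independent on $(y^CR_{k-C})^w$. So $\cL_\Omega+(y^CR_{k-C})^w=H^w$, and
\[
m\cdot\#\Omega=\operatorname{codim}\cL_\Omega\le\operatorname{codim}\cL'
=\operatorname{rank}\psi_Z\le\dim\cD_Z=m\cdot\#\Omega+O(1).
\]
Therefore $\ker\psi_Z$ and $\cL_\Omega/\cL'$ have bounded dimension, which
proves (b).

\smallskip
(c) Let $\mathcal I\subset P_{d+1}$ again be the subspace vanishing on
$\Delta_d$. By \eqref{eq:euler}, $F^{f,h}\in\cL_\Omega$ for $f\in\mathcal I$
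and $h\in R_{c-1}^m$. The latter space has bounded dimension, so
\[
\mathcal F=\{f\in\mathcal I:F^{f,h}\in\cL'\text{ for all }h\}
\]
has bounded codimension in $\mathcal I$. As $n\ge2$, the dimension of
$\mathcal I$ is unbounded, so there is a nonzero $f\in\mathcal F$. It is
squarefree, since no nonzero form of lower degree vanishes on $\Delta_d$.
Writing $\partial_q=\sum_{j\le n}q_j\partial_j$, we have
\[
q\cdot F^{f,h}=d\cdot f\,(q\cdot h)-(\partial_qf)(\ell\cdot h).
\]
If $(q_0,\dots,q_n)$ is not a multiple of $(\ell_0(p),\dots,\ell_n(p))$, the
$1$-jets of $q\cdot h$ and $\ell\cdot h$ at $p$ can be prescribed
independently. Such a pair is then good unless $f(p)=\partial_qf(p)=0$. The
two excluded loci have codimensions $n$ and at least $2$.

\smallskip
(d) By the same argument, $p\in\Omega$ belongs to a good pair if some
$f\in\mathcal F$ is not singular at $\pi(p)$. So it suffices to bound the set
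$\Sigma\subset\Delta_d$ where all $f\in\mathcal F$ are singular.

For $i\ne l$, write $\alpha\prec_{il}\alpha'$ if $\alpha_i<\alpha'_i$ and
$\alpha_l\le\alpha'_l$. In that case $\binom{x}{\alpha'+e_l}\in\mathcal I$ is
singular at $\alpha$ but not at $\alpha'$. The polynomials attached in this
way to a $\prec_{il}$-chain in $\Sigma$ are therefore independent modulo
$\mathcal F$. So every chain has at most $b=\dim\mathcal I/\mathcal F$
elements. Since $m\ge3$, any two distinct points of $\Delta_d$ are comparable
in one of these $m(m-1)$ partial orders. A point of $\Sigma$ is thus
determined by its heights in these orders, and $\#\Sigma\le b^{m(m-1)}$.
\end{proof}

\section{Removing the excess kernel}\label{sec:kernel}

\subsubsection*{Idea of proof}
The kernel of $\psi$ is bounded, so it cannot shrink each time we add a pair.
A kernel element that survives the addition of a general pair determines a
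vector at the new point. These vectors form a global vector field.

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
Let $\kappa_t$ be the generic dimension of $\ker\psi$ on $\cZ_t$. As
$\kappa_0$ is bounded, there is a bounded $t$ with $\kappa_{t+1}\ge\kappa_t$.
Let $Z\in\cZ_t$ be general. All its $q_i$ are nonzero, by Proposition
\ref{prop:base} and the arc used in \eqref{eq:Psi}. Given
$\xi=(\nu,v)\in\ker\psi_Z$, we show that $\nu=0$ and $v_i=Ap_i$ for some
$A\in\fg$.

Extend $\xi$ to a local section of $\cD$ on $(\hX\times W)^I$. For
$F\in\cL_Z$, let $\phi_F=\langle F,\psi(\xi)\rangle$. The differential of
$\phi_F$ at $Z$ does not depend on the extension, because $F$ kills
$\operatorname{im}\psi_Z$. Since $\psi$ has constant rank on $\cZ_t$ near
$Z$, we can choose the extension so that $\phi_F$ vanishes on $\cZ_t$. So
$d\phi_F$ vanishes on $\ker d\sigma$. This gives a linear map
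$\theta:\cL_Z\to H^w$ with $d\phi_F=\langle\theta F,d\sigma\rangle$. Varying
only $q_i$, we find
\begin{equation}\label{eq:old}
\langle\theta F,p_i\otimes q\rangle=\langle F,v_i\otimes q\rangle
\qquad\text{for all }i,\ q\in W,\ F\in\cL_Z .
\end{equation}

Now add one general pair $(p,q)$ as in \eqref{eq:Psi}. It is good, so
$\ker\Psi_0=\ker\psi_Z$ has dimension $\kappa_t$. The kernel at the generic
point of the arc has dimension at least $\kappa_{t+1}\ge\kappa_t$. Hence
$\Psi_\epsilon$ has constant rank, and $(\xi,0)$ extends to an element
$(\xi(\epsilon),v'(\epsilon))$ of its kernel. Apply $F\in\cL_Z$ and
differentiate at $\epsilon=0$. With
$\eta=\tilde\nu(p)+\frac{dv'}{d\epsilon}(0)$, we obtain
\begin{equation}\label{eq:new}
\eta\equiv\nu(p)\bmod T_p,\qquad
\langle\theta F,p\otimes q\rangle=\langle F,\eta\otimes q\rangle
\quad\text{for all }F\in\cL_Z .
\end{equation}

Over the open set of good pairs, the spaces $T_p\otimes q$ form a subbundle
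of the trivial bundle with fiber $\cL_Z^*$. Since \eqref{eq:new} is solvable
at a general pair, it has a unique solution $\eta(p,q)$ at every good pair,
and this solution is regular. By Proposition \ref{prop:base}(c), $\eta$
extends to a regular map $\hX\times W\to H^*$. By uniqueness, it is
homogeneous of degree $1$ in $p$ and degree $0$ in $q$. As the linear system
is complete, $\eta(p,q)=Ap$ for some $A\in\End(H^*)$. So $\nu\in V_0$ is the
image of $A$, which forces $\nu=0$ and $A\in\fg$.

Comparing \eqref{eq:old} and \eqref{eq:new}, we see that $\cL_Z$ kills
$(v_i-Ap_i)\otimes W$, where $v_i-Ap_i\in T_{p_i}$. By Proposition
\ref{prop:base}(d), only boundedly many $v_i-Ap_i$ are nonzero. We also have
$\sum(v_i-Ap_i)\otimes q_i=0$. For $k\gg0$, the spaces $T_p$ at boundedly
many distinct points of $X$ are linearly independent. Hence $v_i=Ap_i$ for
all $i$.
\end{proof}

\section{Inductive degeneration of general pairs}\label{sec:pairs}

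It remains to prove Proposition \ref{prop:pairs}. We replace $\cL$ by a space
of monomials, sliced by the exponent of the first variable, and remove the
slices one at a time. Put
\[
E=w(\delta k+1)^{n-1},\qquad E'=w(\delta k+1)^{n-2}.
\]

\subsection{Reduction to monomials}
Take general sections $y_1=y,y_2,\dots,y_n$ of $B$, and use them as local
coordinates at one of their common zeros. Expand elements of $\cL$ in the
monomials $y^\alpha\mathbf b_j$, where $(\mathbf b_j)$ is the standard basis of
$\bk^w$. Order these lexicographically by $(\alpha,j)$, and let $S$ be the
set of least monomials of nonzero elements of $\cL$. Then $\#S=\dim\cL$.

Every exponent in $S$ lies in $[0,\delta k]^n$. Indeed, $H$ embeds in
$H^0(B^k)$, and the $\alpha_i$ are the successive orders of vanishing along a
flag of linear sections. They are at most $k$ for $i<n$, and the last is at
most the degree of $B^k$ on a curve section.

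Rescaling the $y_i$ and $\mathbf b_j$ by suitable powers of a parameter
degenerates $\cL$ to the span of $S$. So it suffices to prove the required
lower bounds on ranks for this span, with pairs $(y,q)\in\bk^n\times W$. When
all $y_i\neq0$, the conditions of a pair are given by the matrix whose column
at $y^\alpha\mathbf b_j$ is
\begin{equation}\label{eq:column}
q_jy^\alpha\,(1,\alpha_1,\dots,\alpha_n).
\end{equation}

\begin{lemma}\label{lem:slack}
Let $\cM\subset\bk[y_1,\dots,y_r]^w$ be a subspace, with $r\geq1$ and all
exponents in $[0,\delta k]^r$. If $\dim\cM>w(\delta k+1)^{r-1}$, a general
pair imposes $r+1$ independent conditions on $\cM$. If $\cM\ne0$, the
condition $q\cdot F(y)=0$ is nontrivial for a general pair.
\end{lemma}

\begin{proof}
The second claim is clear. For the first, pass to leading monomials. There
are too many for their exponents to lie on an affine hyperplane, so the
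columns \eqref{eq:column} have rank $r+1$.
\end{proof}

Applying this lemma repeatedly proves Proposition \ref{prop:pairs}(a).

\subsection{Removing a slice}
Say that $\cM$ \textbf{reduces} to $\cM'$ by $t$ pairs if
$\dim\cM'=\dim\cM-mt$ and $\cM'$ is a limit of subspaces of $\cM$ cut out by
$t$ pairs. If $t'$ pairs cut $\cM'$ down to zero, then $t+t'$ general pairs
cut $\cM$ down to zero.

\begin{lemma}\label{lem:horace}
Let $\cM=\bigoplus_{i=0}^hy_1^i\cM_i$, where $h\ge1$ and the subspaces
$\cM_i\subset\bk[y_2,\dots,y_n]^w$ have exponents at most $\delta k$. Write
$\dim\cM_h=nr+s+\rho$ with $r,s\ge0$ and $0\le\rho<n$. Assume that $s>E'$ or
$r=\rho=0$, and that
\[
\dim\cM_{h-1}\ge ns+\max\{r,E'\}.
\]
Then $\cM$ reduces by $r+s$ pairs to a space obtained by deleting $\cM_h$ and
replacing $\cM_{h-1}$ with a subspace of codimension $r+ns-\rho$.
\end{lemma}

\begin{proof}
We may assume $s>0$. Choose $r+s$ general pairs $(y',q)$ in the variables
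$y'=(y_2,\dots,y_n)$, and call the last one special. Let $K\subset\cM_h$
consist of those $G$ for which $q\cdot G$ is singular at the first $r$ pairs
and vanishes at the last $s$. Lemma \ref{lem:slack} gives two facts.
\begin{enumerate}
\item[(i)] We have $\dim K=\rho$, and the differential at the special pair is
injective on $K$. This is clear if $r=\rho=0$. Otherwise, singularity at the
first $r$ pairs and the special pair leaves a space of dimension
$s+\rho-n\le s-1$, which the other $s-1$ values cut down to zero.
\item[(ii)] Singularity at the last $s$ pairs and vanishing at the first $r$
are $ns+r$ independent conditions on $\cM_{h-1}$.
\end{enumerate}

Put $x=1/y_1$ and multiply by $x^h$, so that elements of $\cM$ become
$F=\sum x^iF^{(i)}$ with $F^{(i)}\in\cM_{h-i}$. Let $\phi_i$ and $\phi'_i$ be
the value and differential of $q\cdot F^{(i)}$ at $y'$. The conditions of the
pair $((x,y'),q)$ are
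\[
\sum\phi_ix^i=0,\qquad\sum i\phi_ix^{i-1}=0,\qquad\sum\phi'_ix^i=0 .
\]
Place the first $r$ pairs at $x=0$, the special pair at $x=\epsilon^3$, and
the others at $x=\epsilon^2$. If $F\in\cM[[\epsilon]]$ satisfies all the
conditions, then at each pair
\[
\phi_1\in(x),\qquad\phi_0\in(x^2),\qquad\phi'_0+x\phi'_1\in(x^2).
\]
By (i), $F^{(0)}=\epsilon^3G$ with $G|_{\epsilon=0}\in K$. So at $\epsilon=0$
we have $F^{(0)}=0$, and $\phi_1=0$ at all the pairs. Moreover, $\phi'_1=0$
at the $s-1$ pairs placed at $\epsilon^2$, and $\phi'_1$ lies in the image of
$K$ at the special pair. By (ii), these are $r+ns-\rho$ independent
conditions on $\cM_{h-1}$. The limit is thus contained in a space of the
stated form, of dimension $\dim\cM-m(r+s)$. It cannot have smaller dimension,
so it equals that space.
\end{proof}

\subsection{Carrying out the induction}

\begin{proof}[Proof of Proposition \ref{prop:pairs}(b)]
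We may assume that $m$ divides $\dim\cL$. Indeed, $\cL$ lies between
subspaces whose dimensions are the neighboring multiples of $m$, and both
satisfy the hypothesis. We then need to reduce the span of $S$ to zero.

Let $S_h\subset S$ consist of the monomials with $\alpha_1=h$. Its size is
the dimension of the image of $\cL\cap(y^hR_{k-h})^w$ in
$(R_{k-h}/yR_{k-h-1})^w$. So the hypothesis gives
\begin{equation}\label{eq:slices}
\#S_h=a+O(k^{n-2})\quad\text{for }0\le h<C,\qquad
a=\frac{w\delta k^{n-1}}{(n-1)!}.
\end{equation}

\smallskip
\emph{Step 1: removing the high slices.}
Suppose the exponents of a set of monomials affinely span $\mathbb R^n$. Read
the monomials in decreasing order, selecting each one whose exponent is
affinely independent of those already selected. This greedy basis has $m$
elements. Take the coordinates of a pair to be powers of $\epsilon$ whose
weights realize this order. Among the maximal minors of \eqref{eq:column},
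the minor of the greedy basis then dominates all the others. So the span
reduces by one pair to the span of the remaining monomials.

Apply this operation repeatedly to $S$. Let $S^h$ be the set remaining at the
first moment when its exponents with $\alpha_1\ge h$ do not affinely span
$\mathbb R^n$. Up to that moment, no monomial with $\alpha_1<h$ has been
removed. The number $J_h$ of monomials in $S^h$ with $\alpha_1\ge h$ is at
most $E$.

We claim that for some $h$ with $4\le h<C$, the set $S^h$ has no monomial
with $\alpha_1>h$. Suppose not. For each such $h$, the exponents in
$S^h\cap S_h$ then lie in an affine subspace of codimension $2$, so
$\#(S^h\cap S_h)\le E'$. Each operation between $S^{h+1}$ and $S^h$ removes
at least one monomial with $\alpha_1>h$, and so at most $n$ with
$\alpha_1=h$. Therefore
\[
J_h\le J_{h+1}-\frac{\#S_h-E'}{n}+E' .
\]
Summing gives $(C-4)a/n\le E+O(k^{n-2})$. This contradicts the choice of $C$,
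because $E/a$ tends to $(n-1)!\,\delta^{n-2}$.

\smallskip
\emph{Step 2: reducing to two slices.}
We now have a space as in Lemma \ref{lem:horace}, with $4\le h<C$. Its slices
below $h$ have the dimensions \eqref{eq:slices}, and its top slice has
dimension at most $a+O(k^{n-2})$. Remove the slices $h,h-1,\dots,2$ in turn
by that lemma, with $\rho=0$. If the top slice has dimension at most $E'+n$,
take $r=0$. Otherwise take $E'+n<s\le E'+2n$. Let $b_i$ be the dimension of
slice $i$ when it becomes the top slice. Up to errors $O(k^{n-2})$, we have
$b_{i-1}=a-b_i/n$, and hence
\[
b_3\ge\frac a2,\qquad
\frac a2\le b_2\le\Big(1-\frac1{2n}\Big)a,\qquad
\frac{5a}8\le b_1\le a .
\]

Put $a_0=\#S_0$, and let $t=(b_1+a_0)/m$ be the number of pairs still to be
used. When removing slice $2$, we may replace $(s,0)$ by $(s-\rho,\rho)$ for
any $0\le\rho\le n-2$. This increases $t$ by $\rho$ and preserves the
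estimates. So we may assume that $n-1$ divides $a_0-t$.

\smallskip
\emph{Step 3: the last two slices.}
Put $s=(a_0-t)/(n-1)$ and $r=t-s$. Then $nr+s=b_1$ and $r+ns=a_0$. Up to
errors $O(k^{n-2})$, we have
\[
(n^2-1)r=nb_1-a_0\ge a/4,\qquad(n^2-1)s=na_0-b_1\ge a .
\]
So $r,s>E'$, and Lemma \ref{lem:horace} reduces the space to zero.
\end{proof}

This completes the proof of Theorem \ref{thm:ample}.

\section{Further questions}\label{sec:questions}

We have not made the threshold in Theorem \ref{thm:ample} explicit, and some
threshold is needed: canonical curves of genus $4$ already fail
interpolation, as do complete intersections of a quadric and a cubic in
$\bp^4$ \cite[\S\S1.5, 9.5]{L}. In particular, our results do not decide
interpolation for anticanonical del Pezzo surfaces of degrees $5$ through $8$.

\begin{question}
Can the threshold be chosen to depend only on $n$ for embeddings by
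$\omega_X\otimes B^k$ with $B$ very ample?
\end{question}

\begin{question}
Does Theorem \ref{thm:ample}(2) hold in positive characteristic, or for
singular $X$?
\end{question}

\end{document}
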